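\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\bN}{{\mathbb N}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hs}{{\rm hs}}
\newcommand{\bproof}{\noindent{\bf Proof: }}
\newcommand{\eproof}{\hfill $\Box$\medskip}

\begin{document}

\title{Subspaces of $\ell_2(X)$ without a basis and subspaces of $L_1$
with large basis constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a Banach space $X$ is isomorphic to a Hilbert space if every
separable subspace of $\ell_2(X)$ has a basis, and that $L_p$, $1\le p<2$,
has $n$-dimensional subspaces whose basis constants grow like a power of $n$.
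\end{abstract}

\section*{Introduction}

Finite dimensional spaces with large basis constants were first constructed
by Gluskin \cite{G} and Szarek \cite{S1}, by random methods. Szarek \cite{S3}
used such spaces, chosen in $L_q$ with $q>2$, to build a space with the
bounded approximation property and no basis. Mankiewicz and
Tomczak-Jaegermann brought the method into general Banach spaces. They proved
in \cite{MT1} that a space whose finite dimensional subspaces have uniformly
bounded basis constants is of weak cotype 2, and in \cite{MT2} that $X$ is
isomorphic to a Hilbert space if every subspace of every quotient of
$\ell_2(X)$ has a basis. Komorowski and Tomczak-Jaegermann \cite{KT2} reached
this conclusion from subspaces of $\ell_2(X)$ alone, assuming that they all
have unconditional bases. The survey \cite{C} relates the existence of bases
in all subspaces to weak Hilbert spaces. It also singles out the symmetric
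convexified Tsirelson space, which was shown in \cite{CN} to have weak
cotype 2 without having cotype 2.

The random method stops at weak cotype 2, where large random subspaces are
Euclidean. To exploit a lack of type one has had to pass to quotients. In
particular, as far as we know, it has been open whether the finite dimensional
subspaces of $L_1$ have uniformly bounded basis constants. Szankowski's
subspaces of $\ell_p$ without the approximation property \cite{Sza} do not
decide this; see \cite[Question 4.4]{C}.

We give a construction which works inside spaces of cotype 2. Our main result
is that $\ell_2(X)$ has a subspace with an unconditional finite dimensional
decomposition and no basis whenever $X$ is not isomorphic to a Hilbert space.
This removes the quotients from \cite{MT2} and the unconditionality from the
characterization in \cite{KT2}. One cannot go on to replace bases by the
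approximation property, since by \cite{JS} there are non-Hilbertian $X$ for
which all subspaces of $\ell_2(X)$ have that property. We also prove that for
$1\le p<2$ there are $n$-dimensional subspaces of $L_p$ with basis constant at
least $c\,n^{\alpha(1/p-1/2)}$, where $c,\alpha>0$ are universal. This is
optimal up to the value of $\alpha$. Moreover $\ell_p$ itself has a subspace
with an unconditional finite dimensional decomposition and no basis.

Our spaces are copies of $\bR^n$ on which every operator of norm one is close
to a scalar. The norm is made of a bounded number of seminorms, each of which
separates sparse vectors from flat vectors at its own scale. Each scale forces
an operator to almost preserve one prescribed subspace. We take these
subspaces from an expander, so that a bounded number of them suffices in every
dimension. Combining several norms in order to constrain operators is familiar
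from work on unconditional structure, such as \cite{KT1,KT2}. Expansion of a
conjugation action is the idea behind quantum expanders; see \cite{P2}. The
passage from blocks with few operators to an infinite sum follows Szarek
\cite{S2,S3} and Mankiewicz \cite{M}.

The paper is arranged as follows. Section 1 collects the known results we need
and introduces rigid spaces. In Section 2 we find the seminorms in $L_p$ and
in $\ell_2(X)$. Section 3 contains the finite dimensional construction and the
estimate for $L_p$. In Section 4 we prove the main result, and deduce from
Section 3 that $L_2$ is the only rearrangement invariant space on $[0,1]$
whose finite dimensional subspaces have uniformly bounded basis constants.

\section{Notation and Preliminaries}

All spaces are real and all subspaces are closed. We write $L_p=L_p[0,1]$, and
$B(X)$ for the algebra of operators on $X$. The basis constant $bc(E)$ is the
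infimum, over all bases of $E$, of the supremum of the norms of the partial
sum projections. Unexplained terminology is that of \cite{LT}.

We regard $\bR^n$ as a subspace of the space $c_{00}$ of finitely supported
sequences, with unit vectors $(e_\nu)$. The Euclidean norm, and the norm of
any Hilbert space, is denoted by $|\cdot|$. A vector is {\em $s$-sparse} if it
has at most $s$ non-zero coordinates, and $1_Jx$ is the restriction of $x$ to
the set $J$. If $S$ maps $\bR^n$ linearly into a Hilbert space, then $|S|$ is
its Euclidean operator norm and
$$|S|_\hs=\Big(\frac1n\sum_{\nu=1}^n|Se_\nu|^2\Big)^{1/2}.$$
For an operator $T$ on an $n$-dimensional space we put
$\tau(T)=n^{-1}{\rm tr}\,T$.

Type and cotype are defined with independent standard Gaussian variables
$(g_j)$, and $T_2(X)$ is the type 2 constant of $X$. By Kwapie\'n's theorem
\cite{Kw}, a space of type 2 and cotype 2 is isomorphic to a Hilbert space.

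\begin{Def}
A Banach space is $(m,D)$-Euclidean if each of its subspaces of dimension at
most $m$ is $D$-isomorphic to a Hilbert space.
\end{Def}

By John's theorem every space is $(m,\sqrt m)$-Euclidean. By Lewis' theorem
\cite{L}, $L_p$ is $(m,m^{1/p-1/2})$-Euclidean for $1\le p\le2$. We also use
two standard facts. If $1\le p\le q\le2$, then $L_q$ embeds isometrically into
$L_p$. If the finite dimensional subspaces of a separable space embed into
$L_p$ with a uniform constant, then the space embeds into $L_p$.

A space is of {\em weak cotype 2} if, for some $C$ and $\delta>0$, each finite
dimensional subspace $E$ has a subspace of dimension at least $\delta\dim E$
which is $C$-isomorphic to a Hilbert space. The next result is used only in
our last corollary. Part (1) is from \cite{MT1} (see also
\cite[Theorem 4.3]{C}), and part (2) is from \cite[Chapter 10]{P1}.

\begin{Thm}\label{known}
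(1) If the finite dimensional subspaces of $X$ have uniformly bounded basis
constants, then $X$ is of weak cotype 2.

(2) If $X$ is of weak cotype 2, then it has finite cotype, and there is $c>0$
with $\|\sum_{j=1}^nx_j\|\ge c\sqrt n$ for every normalized 1-unconditional
sequence $(x_j)_{j=1}^n$ in $X$.
\end{Thm}

We need Kassabov's theorem on expanders \cite{K}, in its formulation by
Kazhdan constants.

\begin{Thm}\label{kas}
There are constants $L$ and $\kappa_0$ such that each symmetric group
${\rm Sym}(n)$ has a subset $\Sigma$ of at most $L$ elements with the
following property. For every orthogonal representation of ${\rm Sym}(n)$ and
every vector $v$, the distance from $v$ to the invariant vectors is at most
$\kappa_0\max_{\sigma\in\Sigma}|\sigma v-v|$.
\end{Thm}

\begin{Def}
A normed space $E$ of dimension $n\ge2$ is $\eps$-rigid if it can be
identified linearly with $\bR^n$ so that
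$$|T-\tau(T)I|_\hs\le\eps\|T\|\qquad\mbox{for all }T\in B(E).$$
For $1\le p\le2$, it is $(\eps,p)$-rigid if in addition
$|\tau(BA)|\le2\eps\|A\|\|B\|$ whenever $Z$ is an $\ell_p$-sum of Hilbert
spaces and $A:E\to Z$, $B:Z\to E$ are operators.
\end{Def}

Both properties pass to $D$-isomorphic spaces, with $D\eps$ in place of $\eps$.

\begin{Lem}\label{rigid}
Let $E$ be $\eps$-rigid. Then:

(1) $|\tau(ST)-\tau(S)\tau(T)|\le\eps^2\|S\|\|T\|$ for all $S,T\in B(E)$.

(2) $bc(E)\ge1/(3\eps)$.

(3) $E$ is $(\eps,2)$-rigid.
\end{Lem}

\bproof
For (1), apply the Cauchy--Schwarz inequality to
$\tau((S-\tau(S)I)(T-\tau(T)I))$. If $P$ is a projection of rank
$\lfloor n/2\rfloor$, then (1) gives
$2/9\le\tau(P)-\tau(P)^2\le\eps^2\|P\|^2$. This proves (2).

For (3), let $A:E\to H$ and $B:H\to E$ have norm at most 1, where $H$ is a
Hilbert space. We may assume that $H=A(E)$ has dimension $d$ with
$1\le d\le n$. Let $a$ and $b$ be the ordinary Hilbert--Schmidt norms of $A$
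and $B$, and let $U$ be a Haar distributed orthogonal operator on $H$. The
matrix entries of $U$ are uncorrelated and have variance $1/d$. Hence
$$\bE|BUA|_\hs^2=\frac{a^2b^2}{nd},\qquad
\bE\,\tau(BUA)^2\le\frac{a^2b^2}{n^2d}.$$
Since $\|BUA\|\le1$ and $|T-\tau(T)I|_\hs^2=|T|_\hs^2-\tau(T)^2$, we get
$$\eps^2\ge\frac{a^2b^2}{nd}\Big(1-\frac1n\Big)\ge\frac{a^2b^2}{2n^2}
\ge\frac12\tau(BA)^2.$$
\eproof

\section{Rising and Falling Seminorms}

\begin{Def}
Let $0<c,\eta\le1$, $s\in\bN$ and $\beta\ge1$. Let $N$ be a seminorm on
$c_{00}$ with $N(x)\le|x|$ for all $x$. We call $N$ rising, with parameters
$(c,\eta,s,\beta)$, if

(R1) $N(x)\le\eta|x|$ for all $s$-sparse $x$,

(R2) $N(x)\ge c|x|-\beta\|x\|_\infty$ for all $x$.

\noindent We call $N$ falling, with these parameters, if

(F1) $N(x)\ge c|1_Jx|$ for all $x$ and all sets $J$ of at most $s$ elements,

(F2) $N(x)\le\eta|x|+\beta\|x\|_\infty$ for all $x$.
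\end{Def}

Note that $\beta$ may always be increased. Our examples come from sums of
independent variables. Let $(\xi_\nu)$ be independent copies of a symmetric
real variable $\xi$ with $\bE\xi^2=1$ and $\bE\xi^4=\beta^2$, and let
$Z=\sum x_\nu\xi_\nu$. If $\beta\|x\|_\infty\le|x|$, then
$$\bE Z^4\le3|x|^4+\beta^2\|x\|_\infty^2|x|^2\le4|x|^4.$$
H\"older's inequality gives $\|Z\|_1\ge\|Z\|_2^3/\|Z\|_4^2$, so that
\begin{equation}\label{fourth}
\Big\|\sum x_\nu\xi_\nu\Big\|_{L_1}\ge\frac12|x|\qquad
\mbox{if }\beta\|x\|_\infty\le|x|.
\end{equation}
The first example uses three-valued variables, as in \cite{R}.

\begin{Prop}\label{Lpstep}
Let $1\le p<2$, $\gamma=1/p-1/2$, $0<\eta\le1$ and $s\in\bN$. Put
$\rho=\eta^{1/\gamma}/s$. Let $\xi$ take each of the values $\pm\rho^{-1/2}$
with probability $\rho/2$ and vanish otherwise. Then
$N(x)=\|\sum x_\nu\xi_\nu\|_{L_p}$ is rising with parameters
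$(1/2,\eta,s,\rho^{-1/2})$.
\end{Prop}

\bproof
The $L_2$-norm of the sum is $|x|$, so $N(x)\le|x|$. If $x$ is $s$-sparse, the
sum vanishes outside a set of measure at most $s\rho$. Hence
$N(x)\le(s\rho)^\gamma|x|=\eta|x|$. Condition (R2) follows from
(\ref{fourth}) if $\rho^{-1/2}\|x\|_\infty\le|x|$, and otherwise its right
hand side is negative.
\eproof

For a Banach space $X$, let $\cN(X)$ be the set of seminorms $N$ on $c_{00}$
such that for each $n$ there is a linear map $u:\bR^n\to\ell_2(X)$ with
$\|ux\|=N(x)$ for all $x\in\bR^n$.

\begin{Prop}\label{Xstep}
Suppose that $X$ is not isomorphic to a Hilbert space. Then there are $c>0$
and one of the two kinds, rising or falling, such that for all $\eta$ and $s$
the set $\cN(X)$ contains a seminorm of that kind with parameters
$(c,\eta,s,\beta)$ for some $\beta$.
\end{Prop}

\bproof
Let $y_1,\dots,y_d$ be non-zero vectors in a subspace $F$ of $X$, with
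$\sum\|y_j\|^2=1$, and let $0<\rho\le1$. Let $\xi$ equal
$\pm(d/\rho)^{1/2}y_j$, with a uniformly random sign and index, with
probability $\rho$, and let it vanish otherwise. Then $\bE\|\xi\|^2=1$. For
independent copies $(\xi_\nu)$ of $\xi$ put
$$N_\xi(x)=\Big(\bE\Big\|\sum x_\nu\xi_\nu\Big\|^2\Big)^{1/2},\qquad
\Gamma=\Big(\bE\Big\|\sum g_jy_j\Big\|^2\Big)^{1/2}.$$
Since $\xi$ takes finitely many values, $N_\xi\in\cN(X)$. Since $\xi$ is
symmetric, comparison of Rademacher and Gaussian sums gives
$N_\xi(x)\le2T_2(F)|x|$.

The vectors $\xi$ and $\sum g_jy_j$ have the same covariance. Apply
Lindeberg's central limit theorem in the span of the $y_j$. The fourth moments
of $\sum x_\nu\xi_\nu$ are bounded for $|x|=1$, so the second moments
converge. Thus
\begin{equation}\label{clt}
N_\xi(x)\to\Gamma\quad\mbox{uniformly, as }\|x\|_\infty\to0
\mbox{ with }|x|=1.
\end{equation}

{\bf Case I}: $X$ is not of type 2. Choose a finite dimensional $F$ with
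$K=T_2(F)\ge\sqrt s/\eta$, and choose the $y_j$ so that $\Gamma>K/2$. Take
$\rho=1$ and $N=N_\xi/(2K)$. Then $N(x)\le|x|$ and $N(e_\nu)=1/(2K)$, so (R1)
follows from the triangle inequality. By (\ref{clt}) there is $0<\delta\le1$
such that $N(x)\ge|x|/4$ whenever $\|x\|_\infty\le\delta|x|$. Hence (R2) holds
with $c=1/4$ and $\beta=1/\delta$.

{\bf Case II}: $X$ is of type 2. Put $F=X$ and $K=T_2(X)$. By Kwapie\'n's
theorem $X$ is not of cotype 2, so we can choose the $y_j$ with $\Gamma<\eta$.
Take $\rho=1/(2s)$ and $N=N_\xi/(2K)$. By (\ref{clt}) there is $0<\delta\le1$
such that $N(x)\le\eta|x|$ whenever $\|x\|_\infty\le\delta|x|$. Since
$N(x)\le|x|$ always, (F2) holds with $\beta=1/\delta$.

Now let $J$ have at most $s$ elements. Use Jensen's inequality, and then
integrate only over the event that exactly one $\xi_\nu$, $\nu\in J$, is
non-zero. This gives
$$N_\xi(x)^2\ge N_\xi(1_Jx)^2\ge(1-\rho)^{s-1}|1_Jx|^2\ge\tfrac12|1_Jx|^2.$$
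Hence (F1) holds with $c=1/(3K)$.
\eproof

To add up infinitely many blocks we need seminorms which are almost Hilbertian
in low dimensions. We obtain them by averaging over many scales.

\begin{Prop}\label{smooth}
Given $m\in\bN$, the seminorm $N$ in Proposition \ref{Xstep} can be chosen so
that on every subspace $G\subseteq c_{00}$ of dimension at most $m$ there is a
Hilbertian seminorm $h$ with
\begin{equation}\label{hilb}
c\,h(x)-\eta|x|\le N(x)\le h(x)+\eta|x|,\qquad x\in G.
\end{equation}
\end{Prop}

\bproof
Let $\theta=\eta/3$, let $M\ge\theta^{-2}$ be an integer, and put
$\delta_0=1$. For $t=1,\dots,M$ in turn, choose an integer
$s_t\ge\max(s,m/\delta_{t-1}^2)$ and a seminorm $N_t\in\cN(X)$ of the given
kind with parameters $(c,\theta,s_t,\beta_t)$, and put
$\delta_t=\min(\delta_{t-1},\theta/\beta_t)$. Define
$$N(x)=\Big(\frac1M\sum_{t=1}^MN_t(x)^2\Big)^{1/2}.$$
Then $N\in\cN(X)$. Since $\min_tN_t\le N\le\max_tN_t$, it is of the given kind
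with parameters $(c,\eta,s,\max_t\beta_t)$.

Let $d_\nu=\sup\{|x_\nu|:x\in G,\ |x|\le1\}$. This is the length of the
orthogonal projection of $e_\nu$ onto $G$, so $\sum d_\nu^2\le m$. For
$x\in G$ write $x=x^t+y^t+z^t$, where the summands are the restrictions of $x$
to the sets
$$\{\nu:d_\nu>\delta_{t-1}\},\qquad\{\nu:\delta_t<d_\nu\le\delta_{t-1}\},
\qquad\{\nu:d_\nu\le\delta_t\}.$$
They depend linearly on $x$. The vector $x^t$ is $s_t$-sparse, and
$\beta_t\|z^t\|_\infty\le\theta|x|$. The middle sets are disjoint for
different $t$, so $M^{-1}\sum_t|y^t|^2\le\theta^2|x|^2$.

In the rising case $N_t(x^t)\le\theta|x|$ and
$c|z^t|-\theta|x|\le N_t(z^t)\le|z^t|$, and we put $h_t(x)=|z^t|$. In the
falling case $N_t(z^t)\le2\theta|x|$ and $c|x^t|\le N_t(x^t)\le|x^t|$, and we
put $h_t(x)=|x^t|$. In both cases
$$c\,h_t(x)-2\theta|x|-|y^t|\le N_t(x)\le h_t(x)+2\theta|x|+|y^t|.$$
Minkowski's inequality now gives (\ref{hilb}) with
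$h=(M^{-1}\sum_th_t^2)^{1/2}$.
\eproof

\section{Rigid Spaces}

We first choose the subspaces which operators will be forced to preserve.

\begin{Lem}\label{proj}
There are universal constants $r\in\bN$ and $\kappa$ with the following
property. For every $n\ge2$ there are orthogonal projections $P_1,\dots,P_r$
on $\bR^n$ such that, with $Q_i=I-P_i$:

(1) Each $P_i$ and $Q_i$ maps $s$-sparse vectors to $2s$-sparse vectors for
all $s$, and does not increase $\|\cdot\|_\infty$. Moreover $Q_1+Q_2=I$.

(2) Every operator $T$ on $\bR^n$ satisfies
$$|T-\tau(T)I|_\hs\le\kappa\max_i|Q_iTP_i|_\hs+2n^{-1/2}|T|.$$
\end{Lem}

\bproof
Every permutation is a product of two permutations of order at most 2. Factor
each element of the set $\Sigma$ of Theorem \ref{kas} in this way, and let
$U_1,\dots,U_{2L}$ be the permutation matrices of the factors, repeated if
necessary. Put $r=4L$, $P_{2j-1}=\frac12(I+U_j)$ and $P_{2j}=\frac12(I-U_j)$.
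Then (1) is clear.

The group ${\rm Sym}(n)$ acts on the matrices by conjugation, and this action
preserves $|\cdot|_\hs$. The invariant matrix nearest to $T$ is the average
$T_0$ of the conjugates of $T$. We have
$$U_jTU_j-T=-2\,(Q_{2j-1}TP_{2j-1}+Q_{2j}TP_{2j}).$$
Hence Theorem \ref{kas} gives
$$|T-T_0|_\hs\le2\kappa_0\max_j|U_jTU_j-T|_\hs
\le8\kappa_0\max_i|Q_iTP_i|_\hs.$$
Being invariant, $T_0$ has the form $aI+b\Pi$, where $\Pi$ is the orthogonal
projection onto the constant vectors. From $|T_0|\le|T|$ we get $|b|\le2|T|$.
Since $\tau(T_0)=\tau(T)$, the scalar matrix nearest to $T_0$ is $\tau(T)I$.
Therefore $|T_0-\tau(T)I|_\hs\le|b\Pi|_\hs\le2n^{-1/2}|T|$.
\eproof

From now on $r$, $P_i$ and $Q_i$ are as in this lemma. We shall test operators
on random vectors which are sparse, but whose image under any fixed operator
is flat.

\begin{Lem}\label{test}
Let $1\le k\le n$ and $w=k^{-1/2}\sum_{l=1}^k\eps_le_{\nu_l}$, where the signs
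$\eps_l$ and the indices $\nu_l\in\{1,\dots,n\}$ are independent and uniformly
distributed. Then $w$ is $k$-sparse, and every operator $S$ on $\bR^n$
satisfies
$$\bE\langle Sw,w\rangle=\tau(S),\qquad\bE|Sw|^2=|S|_\hs^2,\qquad
(\bE\|Sw\|_\infty^2)^{1/2}\le\sqrt2\,k^{-1/4}|S|.$$
\end{Lem}

\bproof
The covariance of $w$ is $I/n$, which gives the two equalities. A row $y$ of
$S$ has $|y|\le|S|$, and so
$$\bE\langle y,w\rangle^4\le\frac1{kn}\sum_\nu y_\nu^4+\frac3{n^2}|y|^4
\le\frac{4|S|^4}{kn}.$$
Summing over the rows gives $\bE\|Sw\|_\infty^4\le4|S|^4/k$.
\eproof

We can now make the construction.

\begin{Thm}\label{constr}
There is a universal constant $C$ with the following property. Let
$\Lambda\ge2$. Let $N_1,\dots,N_r$ be all rising or all falling, where $N_i$
has parameters $(c,\Lambda^{-r},s_i,\beta_i)$. Put
$k_i=\lceil\beta_i^4\Lambda^{8r+4}\rceil$ and assume that
\begin{equation}\label{scales}
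\beta_1\le\dots\le\beta_r,\qquad s_{i+1}\ge4k_i\quad(i<r),\qquad n\ge k_r.
\end{equation}
Put $\lambda_i=\Lambda^i$ in the rising case and $\lambda_i=\Lambda^{r+1-i}$
in the falling case. Let $E$ be $\bR^n$ with the norm
\begin{equation}\label{norm}
\|x\|=\Big(|x|^2+\sum_{i=1}^r\lambda_i^2N_i(Q_ix)^2\Big)^{1/2}.
\end{equation}
Then $E$ is $C/(c\Lambda)$-rigid. If moreover each $N_i$ satisfies the
conclusion of Proposition \ref{smooth} for some $m$ and $\eta=\Lambda^{-r}$,
then $E$ is $(m,C/c)$-Euclidean.
\end{Thm}

\bproof
Put $R=\sqrt{r+1}\,\Lambda^r$, so that $|x|\le\|x\|\le R|x|$. Let $T\in B(E)$
have $\|T\|\le1$. Then $|T|\le R$, and
$2n^{-1/2}|T|\le2\sqrt{r+1}/\Lambda$. By Lemma \ref{proj} it is enough to fix
$i$ and show that $S=Q_iTP_i$ satisfies $|S|_\hs\le C'/(c\Lambda)$ with a
universal $C'$. We shall use that $|S|\le R$ and
\begin{equation}\label{flat}
\beta_jk_j^{-1/4}R\le\sqrt{r+1}\,\Lambda^{-r-1}\qquad(1\le j\le r).
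\end{equation}

{\bf Case I}: The seminorms are rising. Take $w$ from Lemma \ref{test} with
$k=k_i$, and put $v=P_iw$. We estimate the terms of $\|v\|$. The $i$-th term
vanishes, since $Q_iv=0$. If $j>i$, then $Q_jv$ is $4k_i$-sparse and
$4k_i\le s_j$, so (R1) gives $\lambda_jN_j(Q_jv)\le|w|$. If $j<i$, then
$\lambda_jN_j(Q_jv)\le\Lambda^{i-1}|w|$. Hence $\|v\|\le r\Lambda^{i-1}|w|$.
On the other hand
$$\Lambda^iN_i(Sw)=\lambda_iN_i(Q_iTv)\le\|Tv\|\le\|v\|.$$
By (R2) it follows that
$$c|Sw|\le r\Lambda^{-1}|w|+\beta_i\|Sw\|_\infty.$$
Take $L_2$-norms and use Lemma \ref{test} and (\ref{flat}). We get
$c|S|_\hs\le(r+\sqrt{2r+2})/\Lambda$.

{\bf Case II}: The seminorms are falling. Take $w$ from Lemma \ref{test} with
$k=k_{i-1}$, where $k_0=1$, and put $v=S^*w$. Then $P_iv=v$, so $Q_iv=0$ and
$Q_iTv=SS^*w$. The support $J$ of $w$ has at most $s_i$ elements. By (F1),
\begin{equation}\label{dualtest}
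c|v|^2=c\langle SS^*w,w\rangle\le c|1_JSS^*w||w|
\le N_i(Q_iTv)|w|\le\lambda_i^{-1}\|v\||w|.
\end{equation}
The Euclidean term of $\|v\|$, and each term with $j>i$, is at most
$\lambda_i\Lambda^{-1}|v|$. If $j<i$, then (F2) gives
$\lambda_jN_j(Q_jv)\le|v|+\Lambda^r\beta_{i-1}\|v\|_\infty$. Therefore
$$\|v\|\le r\lambda_i\Lambda^{-1}|v|+r\Lambda^r\beta_{i-1}\|v\|_\infty,$$
where the last term is absent if $i=1$. By Lemma \ref{test} and (\ref{flat})
that term has $L_2$-norm at most $r\sqrt{2r+2}/\Lambda$. Take expectations in
(\ref{dualtest}), and use the Cauchy--Schwarz inequality and
$\lambda_i\ge\Lambda$. We get
$$c|S|_\hs^2\le r\Lambda^{-1}|S|_\hs+r\sqrt{2r+2}\,\Lambda^{-2}.$$
So either $|S|_\hs\le1/\Lambda$ or $c|S|_\hs\le(r+r\sqrt{2r+2})/\Lambda$.
This proves that $E$ is rigid as claimed.

For the last statement, let $G\subseteq E$ have dimension at most $m$. Let
$h_i$ satisfy (\ref{hilb}) for $N_i$ on $Q_i(G)$. Then
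$H(x)=(|x|^2+\sum_i\lambda_i^2h_i(Q_ix)^2)^{1/2}$ is a Hilbertian norm on $G$.
Since $\lambda_i\eta\le1$, we have
$$\|x\|\le H(x)+\sqrt r\,|x|\le(1+\sqrt r)H(x),\qquad
cH(x)\le\|x\|+\sqrt r\,|x|\le(1+\sqrt r)\|x\|.$$
\eproof

Suppose that the $N_i$ come from Proposition \ref{Lpstep}. Each of the $r+1$
terms in (\ref{norm}) is then the $L_p$-norm of a linear image of $x$; for the
first term use Gaussian variables. Replacing the $\ell_2$-sum of these terms
by their $\ell_p$-sum, we see that $E$ is $\sqrt{r+1}$-isomorphic to a
subspace of $L_p$.

\begin{Thm}\label{Lpfinite}
There are universal constants $C$ and $\alpha>0$ such that for all $1\le p<2$
and $n\ge2$ the space $L_p$ has an $n$-dimensional subspace $E$ which is
$Cn^{-\alpha(1/p-1/2)}$-rigid. In particular
$$bc(E)\ge(3C)^{-1}n^{\alpha(1/p-1/2)}.$$
\end{Thm}

\bproof
Put $\gamma=1/p-1/2$, $b=2^r(6r+4)$, $M=n^{1/b}$ and $\Lambda=M^\gamma$. If
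$\Lambda<2$, we take a Euclidean subspace, which is 1-rigid. So assume that
$\Lambda\ge2$. Then $M\ge\Lambda^2\ge4$.

Put $s_1=1$. Given $s_i$, let $N_i$ be the seminorm of Proposition
\ref{Lpstep} with $\eta=\Lambda^{-r}$ and $s=s_i$. Then $\beta_i^2=s_iM^r$,
and we put $s_{i+1}=4k_i$. We have
$$s_{i+1}\le8s_i^2M^{2r}\Lambda^{8r+4}\le s_i^2M^{6r+4}.$$
By induction $k_r\le s_{r+1}\le M^b=n$, so (\ref{scales}) holds. Theorem
\ref{constr} and Lemma \ref{rigid} give the result with $\alpha=1/b$.
\eproof

By Lewis' theorem, $bc(E)\le n^{1/p-1/2}$ for every $n$-dimensional subspace
$E$ of $L_p$. The next estimate is needed only for subspaces of $\ell_p$.

\begin{Prop}\label{prigid}
Let $1\le p\le2$, $1\le q<2$ and $\eps>0$. Then $L_q$ has $(\eps,p)$-rigid
subspaces of arbitrarily large dimension.
\end{Prop}

\bproof
For $p=2$ this follows from Theorem \ref{Lpfinite} and Lemma \ref{rigid}, so
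let $p<2$. Fix $\Lambda\ge2$ and put $R=\sqrt{r+1}\,\Lambda^r$. Let $k$ be a
large integer, to be chosen in terms of $\Lambda$ and $p$. Construct
$N_1,\dots,N_r$ in $L_q$ as in the last proof, but starting from $s_1=2k$. Let
$E$ be given by (\ref{norm}) for any $n\ge k_r$. It suffices to show that
$|\tau(BA)|\le C_p/\Lambda$ whenever $A:E\to(\sum H_l)_p$ and
$B:(\sum H_l)_p\to E$ have norm at most 1. Here $C_p$ denotes constants
depending only on $p$.

Take $w$ from Lemma \ref{test}. Every $Q_iw$ is $s_1$-sparse, so
$\|w\|\le\sqrt{r+1}\,|w|$ by (R1). The norms $N_i$ are invariant under
permutations and changes of sign, and $n\ge\beta_i^2$. Averaging over
permutations and using (\ref{fourth}), we get
$$N_i(x)\ge n^{-1}\|x\|_1N_i(e_1+\dots+e_n)\ge\frac{\|x\|_1}{2\sqrt n},
\qquad x\in\bR^n.$$
Since $Q_1+Q_2=I$, this gives $\|x\|_1/\sqrt n\le4\|x\|/\Lambda$. Identify
$E^*$ with $\bR^n$, and let $y=n^{-1/2}\sum_\nu\pm e_\nu$ with independent
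uniform signs. We have shown that $\|y\|_{E^*}\le4/\Lambda$. Also
$\|x\|_{E^*}\le|x|$ for all $x$.

Let $A_l$ and $B_l$ be the components of $A$ and $B$, and put
$b_l=|B_l^*|_\hs=(\bE|B_l^*y|^2)^{1/2}$. The conjugate exponent $p'$ exceeds
2, so
$$\|(b_l)\|_{p'}\le\max_y\|B^*y\|\le4/\Lambda.$$
Note also that $\tau(BA)=\bE\langle Aw,B^*w\rangle$.

Suppose that $p>1$. Rosenthal's inequality \cite{R}, in its form for Hilbert
space valued sums, gives
$$\bE|B_l^*w|^{p'}\le C_p\Big(b_l^{p'}
+k^{1-p'/2}\frac1n\sum_\nu|B_l^*e_\nu|^{p'}\Big).$$
Summing over $l$, we get
$(\bE\|B^*w\|^{p'})^{1/p'}\le C_p(\Lambda^{-1}+k^{1/p'-1/2})$. Since
$\bE\|Aw\|^2\le r+1$, the desired estimate follows once
$k^{1/p'-1/2}\le1/\Lambda$.

Suppose that $p=1$. If $S:\bR^n\to H$ has $|S|\le1$, then expanding $|Sw|^2$
into its diagonal and off-diagonal terms gives
${\rm Var}\,|Sw|^2\le1/k+2/n\le3/k$. Hence
$$\bE\big(|B_l^*w|-b_l\big)^2\le\bE\big||B_l^*w|^2-b_l^2\big|\le(3/k)^{1/2}.$$
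By the Khintchine--Kahane inequality,
$\sum_l|A_l|_\hs\le2\,\bE\|Ay\|\le2R$. Therefore
$$|\tau(BA)|\le\sum_lb_l\,\bE|A_lw|+(3/k)^{1/4}\sum_l|A_l|_\hs
\le\frac{4\sqrt{r+1}}\Lambda+2R(3/k)^{1/4}.$$
It remains to choose $k\ge(R\Lambda)^4$.
\eproof

\section{Subspaces without a Basis}

The sums considered below have 1-unconditional finite dimensional
decompositions, and hence have the metric approximation property.

\begin{Prop}\label{glue}
Let $1\le p\le2$ and $D\ge1$. Let $E_k$ have dimension $n_k$, and put
$m_k=k+n_1+\dots+n_{k-1}$. Assume that $n_k\ge m_k$, and that $E_k$ is
$(1/m_k,p)$-rigid and $(m_k,D)$-Euclidean for every $k$. Then
$Y=(\sum E_k)_p$ has no basis. Moreover, there is a unital algebra
homomorphism of $B(Y)$ onto $\ell_\infty/c_0$. In particular $Y$ has no
complex structure.
\end{Prop}

\bproof
Let $\pi_k$ be the natural projection onto $E_k$. For $T\in B(Y)$ put
$T_k=\pi_kT|_{E_k}$ and $\tau_k(T)=\tau(T_k)$. If $S,T\in B(Y)$, then
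$$(ST)_k=S_kT_k+\pi_kS(I-\pi_k)T|_{E_k}.$$
The last operator factors through $(\sum_{l\ne k}G_l)_p$, where
$G_l=\pi_lT(E_k)$. If $l<k$, then $\dim G_l\le m_k$. If $l>k$, then
$\dim G_l\le n_k\le m_l$. So each $G_l$ with $l\ne k$ is $D_k$-isomorphic to a
Hilbert space, where $D_k=\max(D,\sqrt{m_k})$. The rigidity of $E_k$ and Lemma
\ref{rigid} give
\begin{equation}\label{char}
|\tau_k(ST)-\tau_k(S)\tau_k(T)|\le\delta_k\|S\|\|T\|,\qquad
\delta_k=\frac1{m_k^2}+\frac{2D_k}{m_k}\to0.
\end{equation}
Thus $T\mapsto(\tau_k(T))_k$ induces a unital homomorphism into
$\ell_\infty/c_0$. Diagonal operators show that it is onto. Since $-1$ is not
a square in the real algebra $\ell_\infty/c_0$, no operator on $Y$ has square
$-I$.

Suppose that $Y$ has a basis, with partial sum projections $(V_j)_{j\ge0}$ of
norm at most $K$. For fixed $k$ we have $\tau_k(V_0)=0$ and $\tau_k(V_j)\to1$.
Since $V_j-V_{j-1}$ has rank one, consecutive values differ by at most
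$2K/n_k$. So for every large $k$ there is $j$ with
$1/3\le\tau_k(V_j)\le2/3$. Taking $S=T=V_j$ in (\ref{char}), we get
$2/9\le\delta_kK^2$. This is false for large $k$.
\eproof

\begin{Thm}\label{Lpinf}
(1) There is an $\ell_2$-sum of finite dimensional spaces which has no basis
and embeds into $L_p$ for every $1\le p<2$.

(2) For every $1\le p<2$ there is an $\ell_p$-sum of finite dimensional spaces
which has no basis and embeds into $\ell_p$.
\end{Thm}

\bproof
Fix $1\le p\le2$; the value $p=2$ will give (1). We choose exponents
$q_k\uparrow2$ and spaces $E_k\subseteq L_{q_k}$ inductively, with $q_1\ge p$
if $p<2$. Given $E_1,\dots,E_{k-1}$, take $q_k<2$ so close to 2 that
$\gamma_k=1/q_k-1/2$ satisfies $\gamma_k\le2^{-k}$ and $m_k^{\gamma_k}\le2$.
By Proposition \ref{prigid} we can take $E_k$ to be $(1/m_k,p)$-rigid and of
dimension at least $m_k$. By Lewis' theorem it is $(m_k,2)$-Euclidean. So
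$Y=(\sum E_k)_p$ has no basis, by Proposition \ref{glue}.

If $p<2$, then each $E_k$ embeds isometrically into $L_p$, and hence is
2-isomorphic to a subspace of $\ell_p$. This proves (2).

Let $p=2$ and fix $l$. Put $Z_l=E_l$ and $Z_k=E_k\oplus_{q_k}Z_{k+1}$ for
$k<l$. By downward induction, $Z_k$ embeds isometrically into $L_{q_k}$. The
norm of $Z_k$ is within a factor $\prod_j2^{\gamma_j}\le2$ of the norm of
$(\sum_{j=k}^lE_j)_2$. As $l$ is arbitrary, $(\sum_{j\ge k}E_j)_2$ embeds into
$L_{q_k}$. This space has finite codimension in $Y$, so $Y$ embeds into
$L_{q_k}$ for every $k$. This proves (1).
\eproof

We now come to the main result.

\begin{Thm}\label{main}
Let $X$ be a Banach space which is not isomorphic to a Hilbert space. Then
$\ell_2(X)$ has a subspace $Y=(\sum E_k)_2$, with $E_k$ finite dimensional and
$bc(E_k)\to\infty$, which has no basis and no complex structure.
\end{Thm}

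\bproof
Let $c$ and the kind of seminorm be given by Proposition \ref{Xstep}. Fix
$m\in\bN$ and $\Lambda\ge2$, and put $s_1=1$. For $i=1,\dots,r$ in turn,
Proposition \ref{smooth} gives a seminorm $N_i\in\cN(X)$ of that kind which
has parameters $(c,\Lambda^{-r},s_i,\beta_i)$ and satisfies (\ref{hilb}). We
increase $\beta_i$ if necessary so that $\beta_i\ge\beta_{i-1}$, and put
$s_{i+1}=4k_i$. Finally take $n\ge\max(k_r,m)$.

The space $E$ defined by (\ref{norm}) embeds isometrically into $\ell_2(X)$.
By Theorem \ref{constr} it is $C/(c\Lambda)$-rigid and $(m,C/c)$-Euclidean.
The constant $D=C/c$ depends on neither $m$ nor $\Lambda$. Hence, by Lemma
\ref{rigid}, we can inductively choose subspaces $E_k$ of $\ell_2(X)$ which
satisfy the assumptions of Proposition \ref{glue} with $p=2$, and they have
$bc(E_k)\ge m_k/3$. Their $\ell_2$-sum embeds isometrically into
$\ell_2(\ell_2(X))=\ell_2(X)$.
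\eproof

\begin{Cor}\label{equiv}
For a Banach space $X$ the following are equivalent:

(1) $X$ is isomorphic to a Hilbert space.

(2) Every separable subspace of $\ell_2(X)$ has a basis.

(3) Every separable quotient of $\ell_2(X)$ has a basis.

(4) The finite dimensional subspaces of $\ell_2(X)$ have uniformly bounded
basis constants.
\end{Cor}

\bproof
Clearly (1) implies the other statements, and by Theorem \ref{main} both (2)
and (4) imply (1). If (1) fails, apply Theorem \ref{main} to $X^*$. The
resulting subspace $Y$ of $\ell_2(X)^*$ is reflexive, and hence weak$^*$
closed. So $Y^*$ is a separable quotient of $\ell_2(X)$. It has no basis,
since $Y$ is reflexive and has none.
\eproof

\begin{Cor}
Suppose that the finite dimensional subspaces of $X$ have uniformly bounded
basis constants. Then:

(1) $X$ is of type $p$ for every $p<2$.

(2) If $X$ is a rearrangement invariant function space on $[0,1]$, then
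$X=L_2$ up to an equivalent norm.
\end{Cor}

\bproof
If (1) fails, then by the Maurey--Pisier theorem \cite{MP} some $L_p$ with
$1\le p<2$ is finitely representable in $X$. This contradicts Theorem
\ref{Lpfinite}.

For (2), normalize $X$ so that $\|f\|_1\le\|f\|_X$. By Theorem \ref{known},
$X$ is of weak cotype 2 and has finite cotype. Hence the simple functions are
dense in $X$, and $L_q\subseteq X$ for some $q<\infty$
\cite[Sections 1.f and 2.b]{LT}. Given a simple function $f\ne0$, let
$(\xi_\nu)$ be independent symmetric variables with $|\xi_\nu|$ distributed as
$|f|$. This sequence is 1-unconditional in $X$. By Theorem \ref{known} and the
central limit theorem,
$$\|f\|_X\le K'\lim_n\Big\|n^{-1/2}\sum_{\nu=1}^n\xi_\nu\Big\|_q
\le K\|f\|_2,$$
where $K'$ and $K\ge1$ do not depend on $f$.

Suppose that $X\ne L_2$. Then for all $\eta$ and $s$ we can choose such an $f$
with $\|f\|_2=1$ and $\|f\|_X\le\eta/\sqrt s$. The seminorm
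$N(x)=K^{-1}\|\sum x_\nu\xi_\nu\|_X$ satisfies $N(x)\le|x|$. By the triangle
inequality and (\ref{fourth}), it is rising with parameters
$(1/(2K),\eta,s,\|f\|_4^2)$. The space $X$ is isomorphic to the direct sum of
$r+1$ copies of itself, and the Rademacher functions span $\ell_2$ in $X$. So
the spaces (\ref{norm}) built from these seminorms embed into $X$ with a
constant independent of $\Lambda$. By Theorem \ref{constr} and Lemma
\ref{rigid} their basis constants are unbounded, a contradiction.
\eproof

\noindent{\bf Remark: }
Corollary \ref{equiv} shows that the two conditions of
\cite[Question 4.4]{C} are equivalent for separable spaces of the form
$\ell_2(X)$. Theorem \ref{main} applies in particular when $X$ is the
convexified Tsirelson space, its dual, or the symmetric space $S(T^2)$ of
\cite{CN}. Our method does not decide whether every subspace of $S(T^2)$
itself has a basis.

\end{document}
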